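\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\br}{{\bf r}}
\newcommand{\Hb}{\overline H}
\newcommand{\Hm}{\overline H^{-}}
\newcommand{\Hp}{\overline H^{+}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Correctors at locally extreme points]{Correctors at locally extreme points and the stochastic homogenization of nonconvex viscous Hamilton-Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}

\noindent We construct sublinear correctors for quasilinear, possibly degenerate, viscous Hamilton-Jacobi equations in stationary ergodic media, at every point which is locally extreme in its level set of the effective Hamiltonian. Neither convexity nor homogenization is assumed. This extends a theorem of Cardaliaguet and Souganidis, and the condition is optimal among locally star-shaped sets. As a consequence, under uniform Lipschitz estimates, homogenization holds almost surely in every isotropic medium, whatever the shape of the Hamiltonian. In the plane it also holds, with no symmetry and no mixing, for coercive positively homogeneous equations such as forced mean curvature motion. This last statement is false in higher dimensions.

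\section*{R\'esum\'e}

\noindent Nous construisons des correcteurs sous-lin\'eaires en tout point localement extr\'emal d'un ensemble de niveau du hamiltonien effectif, sans supposer ni convexit\'e ni homog\'en\'eisation. Sous des estimations lipschitziennes uniformes, il en r\'esulte l'homog\'en\'eisation presque s\^ure dans tout milieu isotrope et, dans le plan, celle des \'equations coercives positivement homog\`enes.

\section{Introduction}

This paper is about correctors for the equation
\begin{equation}\label{e.VHJ}
u^\ep_t-\ep\tr\Big(A\Big(Du^\ep,\frac x\ep,\omega\Big)D^2u^\ep\Big)+H\Big(Du^\ep,\frac x\ep,\omega\Big)=0\quad\text{in }\R^d\times(0,\infty),
\end{equation}
in which the nonnegative matrix $A$ and the Hamiltonian $H$ are stationary ergodic random fields. One expects $u^\ep$ to converge to the solution of a deterministic equation $u_t+\Hb(Du)=0$. For convex Hamiltonians this is due to Souganidis \cite{S} and Rezakhanlou and Tarver \cite{RT} when $A=0$, and to Lions and Souganidis \cite{LS2} and Kosygina, Rezakhanlou and Varadhan \cite{KRV} in the viscous case.
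\smallskip

A corrector at $p\in\R^d$, with constant $c$, is a Lipschitz continuous function $\chi$ such that
\begin{equation}\label{e.cor}
-\tr\big(A(p+D\chi,x,\omega)D^2\chi\big)+H(p+D\chi,x,\omega)=c\ \text{ in }\R^d,\qquad \lim_{|x|\to\infty}\frac{\chi(x)}{|x|}=0.
\end{equation}
Correctors are the basis of the periodic theory of Lions, Papanicolaou and Varadhan \cite{LPV}, but Lions and Souganidis \cite{LS1} showed that random media need not have them. The general existence theorem is that of Cardaliaguet and Souganidis \cite{CS}. It assumes that homogenization holds in probability, and provides a corrector when $p$ is an extreme point of the convex hull of the whole sublevel set $\{\Hb\le\Hb(p)\}$. For a nonconvex $\Hb$ this leaves out all the parts of a level set which lie inside its convex hull. Earlier, Fehrman \cite{Fe} had obtained partial homogenization on the boundary of such convex hulls.
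\smallskip

Without convexity, homogenization itself may fail when $d\ge2$; see Ziliotto \cite{Z}, Feldman and Souganidis \cite{FS}, Feldman, Fermanian and Ziliotto \cite{FFZ} and Jin \cite{J}. The positive results are of four kinds. In one dimension, first-order equations were treated by Armstrong, Tran and Yu \cite{ATY2} and Gao \cite{G1}, and diffusions independent of the gradient by Davini \cite{D}, Kosygina and Yilmaz \cite{KY} and, in the degenerate case, Jin \cite{J}. In any dimension there are results for Hamiltonians assembled from quasiconvex and quasiconcave pieces \cite{ATY1,QTY,G2,J}. Positively homogeneous or star-shaped equations, including forced mean curvature motion, have been homogenized under a finite range of dependence by Armstrong and Cardaliaguet \cite{AC}, Feldman and Souganidis \cite{FS}, Feldman \cite{Fel} and Fischer and Ingmanns \cite{FI}. Finally, \cite[Corollary 3.9]{CS} states homogenization in probability when the law is isotropic \emph{and} the equation is star-shaped, that is, $A$ is $0$-homogeneous in $p$ and
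\begin{equation}\label{e.star}
0\le H(\lambda p,x,\omega)\le\lambda H(p,x,\omega)\quad\text{for }\lambda\in[0,1].
\end{equation}

Our main result removes the homogenization hypothesis from the theorem of \cite{CS}, and replaces its global condition on the sublevel set by a local condition on the level set. Because it is local, the result can be applied inside a region where homogenization is supposed to fail, and in several situations this is contradictory. We find in this way that isotropy alone implies almost sure homogenization in every dimension, and that, for coercive $H$, star-shapedness alone implies it when $d=2$. We also give examples which show that the local condition and the restriction to $d=2$ are sharp.
\smallskip

From \cite{CS}, which follows Damron and Hanson \cite{DH}, we take the idea of building an invariant measure on entire solutions and looking at their random asymptotic slope. There the slope is controlled through its mean. The new step is a lower bound on the probability that the slope belongs to a small convex set $K$. We obtain it by sup-convolving the approximate correctors with the support function of $K$ and estimating the density of the approximate contact set, somewhat as in the Alexandrov-Bakelman-Pucci inequality.

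\section{The assumptions and the main results}

Let $\P$ be a Borel probability measure on a Polish space $\Omega$, and let $(x,\omega)\mapsto\tau_x\omega$ be a continuous, measure preserving and ergodic action of $\R^d$. The Hamiltonian $H$ and the symmetric nonnegative matrix $A$, the latter defined for $p\ne0$, are continuous and satisfy $(A,H)(p,x,\tau_z\omega)=(A,H)(p,x+z,\omega)$. We write
$$
F_\omega[u]:=-\tr\big(A(Du,x,\omega)D^2u\big)+H(Du,x,\omega).
$$
Differential inequalities are meant in the viscosity sense \cite{CIL}. We suppose that $A$ either extends continuously to $p=0$ or is positively $0$-homogeneous in $p$, in which case the usual semicontinuous envelopes are used at $p=0$. In both cases solutions are stable under locally uniform convergence together with convergence of $\omega$.
\smallskip

{\bf Assumption (H).} It has two parts.

(H1) For all $p\in\R^d$, $\delta>0$ and $\omega\in\Omega$, the equation
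\begin{equation}\label{e.delta}
\delta v+F_\omega[p\cdot x+v]=0\quad\text{in }\R^d
\end{equation}
has a unique bounded Lipschitz solution $v^{\delta,p}(\cdot,\omega)$. For each $R$ there is $C_R>0$ such that $\|\delta v^{\delta,p}\|_\infty+\|Dv^{\delta,p}\|_\infty\le C_R$ when $|p|\le R$.

(H2) For all $L,\eta>0$ there is $\Lambda=\Lambda(L,\eta)\ge1$ with the following property. If $\omega\in\Omega$, $z\in\R^d$, $\alpha,\beta\in\R$, and $u,v$ are $L$-Lipschitz functions with
$$
F_\omega[u]\le\alpha,\qquad F_\omega[v]\ge\beta\qquad\text{and}\qquad u-v\le(u-v)(z)+1\quad\text{in }B_\Lambda(z),
$$
then $\beta\le\alpha+\eta$.
\smallskip

These are the two hypotheses of \cite{CS}, a Lipschitz estimate and a comparison principle. The form of the second is left unspecified there, and (H2) is the uniform version that we use. Lemma \ref{l.comp} checks it under the customary regularity of the coefficients.
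\smallskip

Since homogenization is not assumed, we work with
\begin{equation}\label{e.Hpm}
\Hm(p):=\liminf_{\delta\to0}\big(-\delta v^{\delta,p}(0,\omega)\big),\qquad \Hp(p):=\limsup_{\delta\to0}\big(-\delta v^{\delta,p}(0,\omega)\big).
\end{equation}
By Lemma \ref{l.env}, these functions are continuous and almost surely deterministic. We say that \emph{homogenization holds} if they coincide, and then write $\Hb$ for both. In that case Lemma \ref{l.env} gives $-\delta v^{\delta,p}\to\Hb(p)$ almost surely and uniformly on balls of radius $R/\delta$. This is the input of the perturbed test function method for \eqref{e.VHJ} (see, for instance, \cite{AC}), which we do not repeat. In general, the level set of height $c$ is the closed set
$$
Z_c:=\{q\in\R^d:\ \Hm(q)\le c\le\Hp(q)\}.
$$
It equals $\{\Hb=c\}$ when homogenization holds.
\smallskip

Let $Z$ be closed and $p\in Z$. We call $p$ a \emph{locally extreme} point of $Z$ if it is an extreme point of $\conv(Z\cap\overline B_r(p))$ for some $r>0$. The proof needs less. We call $p$ a \emph{weakly extreme} point of $Z$ if there is $\kappa>0$ such that every neighborhood of $p$ contains a compact convex neighborhood $K$ of $p$ for which some affine function $a$ satisfies
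\begin{equation}\label{e.weak}
\min_Ka<0,\qquad\max_Ka\le1,\qquad a(p)\ge\kappa,\qquad Z\cap\partial K\cap\{a\ge0\}=\emptyset.
\end{equation}
Thus $Z$ misses a cap of $\partial K$, and $p$ lies a fixed fraction of the way up this cap. Locally extreme points are weakly extreme (Lemma \ref{l.loc}), and so are, for example, inflection points of planar curves (Lemma \ref{l.graph}).

\begin{thm}\label{t.main}
Assume {\bf (H)}. Let $c\in\R$ and let $p$ be a locally extreme point, or more generally a weakly extreme point, of $Z_c$. Then $\Hm(p)=\Hp(p)=c$ and, for $\P$-a.e.\ $\omega$, there exists a corrector at $p$ with constant $c$. It can be chosen with stationary increments on an extension of the probability space.
\end{thm}

The last sentence means that there is a translation invariant probability measure on pairs $(\omega,\chi)$ satisfying \eqref{e.cor} and $\chi(0)=0$, whose first marginal is $\P$.

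Theorem \ref{t.main} contains the main theorem of \cite{CS}; see the comment after Corollary \ref{c.hull}. It also applies, for instance, wherever $Z_c$ is a $C^2$ hypersurface with definite second fundamental form, regardless of the side on which the sublevel set lies and of the rest of $Z_c$.
\smallskip

The second result is the application to homogenization.

\begin{thm}\label{t.hom}
Assume {\bf (H)} and one of the following conditions.
\begin{enumerate}
\item[(i)] $d\ge2$ and the law is isotropic: for every rotation $O$, the field $(p,x)\mapsto(O^TA(Op,Ox,\cdot)O,\,H(Op,Ox,\cdot))$ has the law of $(A,H)$.
\item[(ii)] $d=2$, $A$ is $0$-homogeneous in $p$, \eqref{e.star} holds, and $H\to+\infty$ as $|p|\to\infty$, uniformly in $(x,\omega)$.
\item[(iii)] $d=1$.
\item[(iv)] $d=2$, and $A$ and $H-p_2$ do not depend on $p_2$.
\end{enumerate}
Then homogenization holds. Moreover, a corrector exists almost surely at every $p$ which is not the midpoint of a nondegenerate segment on which $\Hb$ is constant, provided in case {\rm(ii)} that $\Hb(p)>0$.
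\end{thm}

Case (i) puts no restriction on the shape of $H$. Case (ii) includes planar forced mean curvature motion in an arbitrary stationary ergodic medium. Here $A=I-p\otimes p/|p|^2$ and $H=f(x,\omega)|p|$, with $f$ positive, uniformly bounded and Lipschitz, and (H1) holds under the condition $\inf(f^2-|Df|)>0$ of Lions and Souganidis \cite{LS3}; see also \cite{AC}. Case (iii) is known, for superlinear $H$, when $A$ does not depend on $p$ \cite{D,KY,J}, and what we add is the quasilinear case. Case (iv) describes time-dependent media in one space dimension, with $x_2$ as the time variable. There (H1) includes a Lipschitz bound in time and is a substantial restriction.
\smallskip

Theorem \ref{t.hom} suggests that, once homogenization holds, a corrector might exist at every $p$ which is not the midpoint of a segment in its level set. This is false. Let $1\le n\le d$, let $e_0,\dots,e_n\in\R^d$ be the vertices of an $n$-simplex with $0$ in its relative interior, and set $T:=\bigcup_{i=0}^n[0,e_i]$. For $n\ge2$, the origin is not the midpoint of any nondegenerate segment in $T$.

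\begin{thm}\label{t.sharp}
There is a medium satisfying {\bf (H)}, with $A=0$ and $H$ Lipschitz and coercive, for which homogenization holds, $\{\Hb=0\}=T$ and, almost surely, no point of $T\setminus\{e_0,\dots,e_n\}$ has a corrector.

Consequently, let $Z$ be a closed set and $p\in Z$ a point such that $[p,q]\subset Z$ for all $q\in Z$ close to $p$. Then the following are equivalent:
\begin{enumerate}
\item[(a)] $p$ is a locally extreme point of $Z$;
\item[(b)] every medium satisfying {\bf (H)}, for which homogenization holds and $\{\Hb=\Hb(p)\}\subset Z$, has almost surely a corrector at $p$.
\end{enumerate}
\end{thm}

The equivalence applies at all points of a finite union of closed convex sets. The dimension in case (ii) of Theorem \ref{t.hom} cannot be improved either.

\begin{prop}\label{p.three}
For every $d\ge3$ there is a medium satisfying {\bf (H)}, with $A=0$ and $H$ coercive and positively $1$-homogeneous in $p$, for which homogenization fails.
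\end{prop}

We leave two questions open: whether weak extremality is necessary for (b) when $Z$ is an arbitrary closed set, and whether stationary increments can be achieved on $\Omega$ itself.

\section{The proof of Theorem \ref{t.main}}

We begin by checking that (H2) is what the standard comparison argument gives.

\begin{lem}\label{l.comp}
Suppose that $A=\sigma\sigma^T$ and that, for every $R>1$ and uniformly in $\omega$, $\sigma$ is bounded and Lipschitz in $x$ on $\{0<|p|\le R\}$, $\sigma$ is uniformly continuous in $(p,x)$ on $\{1/R\le|p|\le R\}$, and $H$ is uniformly continuous in $(p,x)$ on $\{|p|\le R\}$. Then {\rm(H2)} holds.
\end{lem}

\begin{proof}
Take $z=0$ and let $(x,y)$ maximize
$$u(x)-v(y)-\frac{|x-y|^4}{4\ep}-\frac{8|x|^2}{\Lambda^2}$$
over $\overline B_\Lambda\times\overline B_\Lambda$. Comparing with $(x,x)$ gives $|x-y|^3\le4L\ep$. For $\ep$ small in terms of $L$, comparing with $(0,0)$ gives $|x|\le\Lambda/2$, and the maximum is interior. Let $\xi=|x-y|^2(x-y)/\ep$ and $\xi'=\xi+16x/\Lambda^2$, so that $|\xi|\le4L$ and $|\xi'-\xi|\le8/\Lambda$. The maximum principle for semicontinuous functions \cite[Theorem 3.2]{CIL} yields
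$$
\beta-\alpha\le C\frac{|x-y|^2}{\ep}\,|\sigma(\xi',x,\omega)-\sigma(\xi,y,\omega)|^2+\frac C{\Lambda^2}+|H(\xi',x,\omega)-H(\xi,y,\omega)|,
$$
where at a zero gradient $\sigma$ stands for one of its limit values. If $|\xi|\le\ep$, then $|x-y|^2/\ep\le\ep^{1/3}$ and the first term is at most $C\ep^{1/3}$. Otherwise it is at most $C|x-y|^4/\ep+o(1)\le C\ep^{1/3}+o(1)$, where $o(1)\to0$ uniformly as $\Lambda\to\infty$ for fixed $\ep$. It suffices to choose first $\ep$ and then $\Lambda$.
\end{proof}

\begin{lem}\label{l.loc}
A locally extreme point of a closed set $Z$ is weakly extreme.
\end{lem}

\begin{proof}
We check \eqref{e.weak} with $\kappa=1/4$ and $K\subset\overline B_\ep(p)$, for all small $\ep$. If $Z$ misses $\partial B_\ep(p)$, take $K=\overline B_\ep(p)$ and any $a$ with $a(p)=1/4$ and $|Da|=1/(2\ep)$.

Otherwise, consider the compact convex hull of $\{(q,|q-p|):q\in Z\cap\overline B_\ep(p)\}$. By extremality, its only point above $p$ is $(p,0)$. A hyperplane which separates it strictly from $(p,\ep/4)$ is therefore the graph of an affine function $b$ with $b(p)<\ep/4$ and $b(q)>|q-p|$ on $Z\cap\overline B_\ep(p)$. Take $a=1/2-b/\ep$ and $K=\overline B_\ep(p)\cap\{a\le1\}$. Since $a<1/2$ on $Z\cap\overline B_\ep(p)$, we have $Z\cap\partial K=Z\cap\partial B_\ep(p)$, and $a<0$ on this nonempty set.
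\end{proof}

From now on {\bf (H)} is in force. We record one consequence. Let $u$ be a subsolution of \eqref{e.delta} for $p$ and $v$ a supersolution for $q$, both bounded and $M$-Lipschitz, with $|p|,|q|\le M$. Let $\Lambda=\Lambda(2M,\eta)$. Then
\begin{equation}\label{e.comp}
\sup_{\R^d}\delta(u-v)\le\eta+(2M\Lambda+1)\delta\qquad\text{if }|p-q|\le\frac1{2\Lambda}.
\end{equation}
Indeed, apply (H2) to $p\cdot x+u$ and $q\cdot x+v$ at a point $z$ where $u-v$ is within $1/2$ of its supremum, with $\alpha=-\delta u(z)+M\Lambda\delta$ and $\beta=-\delta v(z)-M\Lambda\delta$.
\smallskip

We use the ergodic theorem in the following form \cite[Theorem 7.2]{JKO}. Given a measure preserving action of $\R^d$ and a bounded measurable $f$, for almost every $\omega$ the functions $x\mapsto f(\tau_{rx}\omega)$ converge weakly in $L^1_{\rm loc}(\R^d)$, as $r\to\infty$, to a constant $\bar f(\omega)$. The function $\bar f$ has the same mean as $f$, and is deterministic if the action is ergodic.

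The next lemma is essentially contained in \cite[Section 4]{Fe}.

\begin{lem}\label{l.env}
There are continuous deterministic functions $\Hb^\pm$ such that, almost surely, \eqref{e.Hpm} holds for all $p$. For integers $j,m\ge1$, let $G_{j,m}$ be the set of $\omega$ such that
$$
\Hm(q)-\frac1j\le-\delta v^{\delta,q}(x,\omega)\le\Hp(q)+\frac1j\quad\text{whenever }\ \delta\le\frac1m,\ \ |q|\le j,\ \ |x|\le\frac j\delta.
$$
Then $G_{j,m}$ is closed and increases with $m$, and $\P(G_{j,m})\to1$ as $m\to\infty$.
\end{lem}

\begin{proof}
By uniqueness and stability, $v^{\delta,q}$ is stationary and continuous in $\omega$. Hence $G_{j,m}$ is closed. For fixed $q$, the limits in \eqref{e.Hpm} are translation invariant by the Lipschitz bound, and thus almost surely constant. Estimate \eqref{e.comp} shows that they are continuous in $q$ for every $\omega$, which gives the first claim.

Fix $q$ and $R,\eta>0$. For some $\delta_0>0$, the event
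$$
S=\{\omega:\ \Hm(q)-\eta\le-\delta v^{\delta,q}(0,\omega)\le\Hp(q)+\eta\ \text{ for all }\delta\le\delta_0\}
$$
has positive probability. Cover $\overline B_R$ by finitely many balls of diameter $\eta$ and apply the ergodic theorem to ${\bf 1}_S$. Almost surely, for all small $\delta$, every $x\in\overline B_{R/\delta}$ is then within distance $\eta/\delta$ of a point $z$ with $\tau_z\omega\in S$. So the inequalities defining $S$ hold at $x$, with $(1+C_{|q|})\eta$ in place of $\eta$. By \eqref{e.comp}, only finitely many $q$ in $\overline B_j$ need to be considered, and the last claim follows.
\end{proof}

Let $\Omega_0\subset\bigcap_j\bigcup_mG_{j,m}$ be a Borel set of full probability on which \eqref{e.Hpm} holds for all $p$. We also require the conclusion of the ergodic theorem to hold on $\Omega_0$ for each ${\bf 1}_{G_{j,m}}$, and for a countable family of bounded continuous functions which determines weak convergence of probability measures on $\Omega$. Define the closed sets
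$$
E_c:=\{q\in\R^d:\ \Hm(q)=\Hp(q)=c\}.
$$
As in \cite{LS1}, a corrector identifies the limit.

\begin{lem}\label{l.ident}
If, for some $\omega\in\Omega_0$, there is a corrector $\chi$ at $q$ with constant $c$, then $q\in E_c$.
\end{lem}

\begin{proof}
Assume that $\chi(0)=0$, fix $\eta>0$, and let $\Lambda$ be given by (H2) for $q\cdot x+\chi$ and $q\cdot x+v^{\delta,q}$. The number $M=\sup_x(\chi(x)-|x|/\Lambda)$ is finite, and $\chi-v^{\delta,q}-|x|/\Lambda$ attains its maximum at some point $z$. There (H2) gives $-\delta v^{\delta,q}(z)\le c+\eta+C\Lambda\delta$. Comparing $z$ with $0$ gives $-v^{\delta,q}(0)\le-v^{\delta,q}(z)+M$. Hence $\Hp(q)\le c+\eta$. The proof that $\Hm(q)\ge c-\eta$ is symmetric.
\end{proof}

We now build the invariant measures. The construction in \cite{CS} averages over $\omega$ and relies on the convergence in probability of a subsequence of $\delta v^{\delta,p}(0,\cdot)$ to a constant (Lemma 3.2 there). We were not able to verify this convergence when homogenization is not assumed, and we avoid it by fixing $\omega$ and averaging in space.

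Fix $p\in\R^d$ and $\omega\in\Omega_0$, and set $c:=\Hm(p)$. Choose $\delta_n\to0$ such that $v_n:=v^{\delta_n,p}(\cdot,\omega)$ satisfies $-\delta_nv_n(0)\to c$. By the definition of $\Omega_0$,
$$
\ep_n:=\delta_n+\delta_n\sup_{|x|\le1/\delta_n}\big(v_n(x)-v_n(0)\big)\longrightarrow0.
$$
If $p\in E_c$, this remains true with $|v_n(x)-v_n(0)|$ in the supremum, and in that case we use this larger $\ep_n$. Put
$$
r_n:=\sqrt{\ep_n}/\delta_n,\qquad u_n(x):=p\cdot x+v_n(x)-v_n(0),\qquad L:=|p|+C_{|p|}.
$$
The $u_n$ are $L$-Lipschitz, $r_n\to\infty$ and $\delta_nr_n\to0$. Since $F_\omega[u_n]=-\delta_nv_n$, for all $R,\eta>0$ and all large $n$ we have
\begin{equation}\label{e.almost}
c-\eta\le F_\omega[u_n]\le c+\eta\quad\text{in }B_{Rr_n}.
\end{equation}
Along a subsequence, $u_n(r_n\,\cdot)/r_n$ converges locally uniformly to a function $U$. The choice of $r_n$ gives
\begin{equation}\label{e.U}
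U(0)=0,\qquad U(x)\le p\cdot x,\qquad\text{and}\qquad U(x)=p\cdot x\ \text{ if }p\in E_c.
\end{equation}

Let $\Theta$ be the compact space of $L$-Lipschitz functions on $\R^d$ which vanish at $0$, with locally uniform convergence. Translations act on $\Omega\times\Theta$ by $\tilde\tau_x(\omega',\theta)=(\tau_x\omega',\theta(x+\cdot)-\theta(x))$. For a bounded, open, convex and nonempty set $Q\subset\R^d$, let $\mu_n$ be the law of $\tilde\tau_x(\omega,u_n)$ when $x$ is uniformly distributed in $r_nQ$. The first marginals converge to $\P$, so the sequence is tight. We pass to a subsequence converging to a measure $\mu$.

\begin{lem}\label{l.mu}
The measure $\mu$ is invariant and its first marginal is $\P$. For $\mu$-a.e.\ $(\omega',\theta)$, we have $F_{\omega'}[\theta]=c$ in $\R^d$ and $\theta(x)=\br\cdot x+o(|x|)$ for some $\br=\br(\theta)\in E_c\cap\overline B_L$. Moreover, $\int\br\,d\mu=\fint_QDU$.
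\end{lem}

\begin{proof}
Invariance holds because $|(z+r_nQ)\triangle r_nQ|=o(r_n^d)$ for each $z$. Every point of the support of $\mu$ is a limit of points $\tilde\tau_{x_n}(\omega,u_n)$ with $x_n\in r_nQ$. The equation thus follows from \eqref{e.almost} and stability.

The function $f(\theta)=\fint_{B_1}D\theta$ is continuous on $\Theta$. Moreover, $x\mapsto f(\theta(x+\cdot)-\theta(x))$ is the gradient of $x\mapsto\fint_{B_1(x)}\theta$, which is within $L$ of $\theta$. By the ergodic theorem for $\mu$, almost surely every locally uniform limit of $\theta(r\,\cdot)/r$ has the constant gradient $\br:=\bar f$. This is the asserted expansion, and Lemma \ref{l.ident} gives $\br\in E_c$. Finally, $\int\br\,d\mu=\lim\int f\,d\mu_n=\fint_QDU$, since uniform convergence of equi-Lipschitz functions implies weak convergence of their gradients.
\end{proof}

As $U$ is in general only known to lie below $p\cdot x$, the shape of $Q$ matters.

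\begin{lem}\label{l.Q}
Given $e\ne0$ and $M,\gamma>0$, one can choose $Q$ so that $\fint_Qe\cdot(DW-p)\ge-\gamma$ for every $M$-Lipschitz function $W$ with $W(0)=0$ and $W(x)\le p\cdot x$.
\end{lem}

\begin{proof}
Let $Q=\{y-te:\ y\perp e,\ |y|<s,\ 0<t<1\}$ and $\widetilde W=W-p\cdot x$. The mean in question is the average over $y$ of $\widetilde W(y)-\widetilde W(y-e)\ge-(M+|p|)s$. Take $s$ small.
\end{proof}

A first consequence is a version of results in \cite{Fe,CS}.

\begin{cor}\label{c.hull}
Every $p\in\R^d$ belongs to $\conv E_c$, where $c=\Hm(p)$.
\end{cor}

\begin{proof}
Otherwise there are $e\ne0$ and $\gamma>0$ with $e\cdot(q-p)\le-2\gamma$ on the compact set $E_c\cap\overline B_L$. Lemma \ref{l.mu} then gives $\fint_Qe\cdot(DU-p)\le-2\gamma$ for every $Q$, which contradicts Lemma \ref{l.Q}.
\end{proof}

Suppose, as in \cite{CS}, that $-\delta v^{\delta,q}(0,\cdot)\to\Hb(q)$ in probability for all $q$. Then $\Hm\le\Hb\le\Hp$, and the corollary gives $\{\Hb=c\}\subset Z_c\subset\conv\{\Hb\le c\}$ for every $c$. A point of $\{\Hb=c\}$ which is extreme in the last set is therefore locally extreme in $Z_c$, so that Theorem \ref{t.main} implies \cite[Theorem 2.1]{CS}.
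\smallskip

We come to the main estimate, which localizes the slope. We keep $p$, $\omega$, $c=\Hm(p)$ and $U$ as above.

\begin{lem}\label{l.key}
Let $K$ be a compact, strictly convex neighborhood of $p$, with support function $h(z)=\max_{q\in K}q\cdot z$. Let $a$ be an affine function such that
$$
a\le1\ \text{ on }K\qquad\text{and}\qquad\Hm>c\ \text{ on }\partial K\cap\{a\ge0\}.
$$
Then $W(x):=\max_y\{U(y)-h(y-x)\}$ is Lipschitz, $U(x)\le W(x)\le p\cdot x$ and, for every choice of $Q$,
$$
\mu(\br\in K)\ge\fint_Qa(DW)\,dx.
$$
\end{lem}

\begin{proof}
\emph{Step 1: the sup-convolution.} Since $p$ is interior to $K$, there is $s>0$ with $h(z)\ge p\cdot z+s|z|$. By \eqref{e.U}, $U(y)-h(y-x)\le p\cdot x-s|y-x|$, which gives the properties of $W$. It also allows us to fix $M$ such that $Q\subset B_M$ and $U(y)-h(y-x)\le U(x)-1$ for $x\in Q$ and $|y|\ge M$. Set
$$
w_n(x):=\max_{|y|\le2Mr_n}\{u_n(y)-h(y-x)\}.
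$$
For large $n$ and $x\in r_nQ$, all maximizers lie in $B_{Mr_n}$. The equi-Lipschitz functions $w_n(r_n\,\cdot)/r_n$ converge uniformly to $W$ on $Q$. As $a$ is affine,
\begin{equation}\label{e.mean}
\fint_{r_nQ}a(Dw_n)\longrightarrow\fint_Qa(DW).
\end{equation}
Subadditivity of $h$ gives $w_n(x)-w_n(x')\le h(x-x')$, so $Dw_n\in K$ almost everywhere. Because $K$ is strictly convex, $h$ is $C^1$ away from $0$, with $Dh\in\partial K$. If $w_n$ is differentiable at $x$ and $y\ne x$ is a maximizer, then $u_n(y)-h(y-\cdot)$ touches $w_n$ from below at $x$. Hence
\begin{equation}\label{e.grad}
Dw_n(x)=Dh(y-x)\in\partial K.
\end{equation}

\emph{Step 2: the constants.} Choose $\eta>0$ with $\Hm>c+3\eta$ on $\partial K\cap\{a\ge0\}$. Let $R_K=\max_K|q|$, $C=C_{R_K}$ and $\Lambda=\Lambda(L+R_K+C,\eta)$. By homogeneity, there is $\vartheta\in(0,1/2]$ such that, for $\xi\neq0$,
\begin{equation}\label{e.h}
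h(\xi')\le h(\xi)+Dh(\xi)\cdot(\xi'-\xi)+\frac{|\xi'-\xi|}{2\Lambda}\qquad\text{if }|\xi'-\xi|\le\vartheta|\xi|.
\end{equation}
Fix an integer $j\ge\max\{1/\eta,R_K,16C\Lambda/\vartheta\}$. Given $m\ge1$, set $R=\max\{8C\Lambda m,2\Lambda\}/\vartheta$. None of these constants depends on $n$. We take $n$ so large that $F_\omega[u_n]\le c+\eta$ in $B_{2Mr_n}$.
\smallskip

\emph{Step 3: distant maximizers.} Let $x\in r_nQ$ be a point of differentiability of $w_n$ with $\tau_x\omega\in G_{j,m}$, and suppose that it has a maximizer $y$ with $\rho:=|y-x|\ge R$. We claim that $a(Dw_n(x))<0$.

Let $q=Dh(y-x)$ and $B=\overline B_{\vartheta\rho}(y)$. This ball is contained in $B_{2Mr_n}$ and in $B_{2\rho}(x)$. The maximality of $y$ and \eqref{e.h} give
\begin{equation}\label{e.flat}
u_n(z)\le u_n(y)+q\cdot(z-y)+\frac{|z-y|}{2\Lambda}\qquad\text{for }z\in B.
\end{equation}
We compare $u_n$ with the approximate corrector for $q$ at the scale of $B$. Let $\delta=8C\Lambda/(\vartheta\rho)$ and $\psi(z)=q\cdot z+v^{\delta,q}(z,\omega)$. Then $\delta\le1/m$ and $j/\delta\ge2\rho$. Since $\tau_x\omega\in G_{j,m}$, it follows that
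$$
F_\omega[\psi]=-\delta v^{\delta,q}\ge\Hm(q)-\eta\quad\text{in }B_{2\rho}(x).
$$
Let $z_0$ maximize $\Phi(z)=u_n(z)-\psi(z)-|z-y|/\Lambda$ over $B$. By \eqref{e.flat} and the bound $|v^{\delta,q}|\le C/\delta$,
$$
0\le\Phi(z_0)-\Phi(y)\le\frac{2C}\delta-\frac{|z_0-y|}{2\Lambda},
$$
that is, $|z_0-y|\le\vartheta\rho/2$. As $\vartheta\rho\ge2\Lambda$, the ball $B_\Lambda(z_0)$ lies in $B$, and $u_n-\psi\le(u_n-\psi)(z_0)+1$ on it. Now (H2) yields $\Hm(q)\le c+3\eta$. Since $q\in\partial K$, the choice of $\eta$ forces $a(q)<0$, and the claim follows from \eqref{e.grad}.
\smallskip

\emph{Step 4: nearby maximizers.} Let $C'=(L+R_K)R$ and, for $N\ge1$, consider the closed set
$$\Theta_N=\{\theta\in\Theta:\ \theta\le h+C'\ \text{ on }\overline B_N\}.$$
If $x\in r_nQ$ has a maximizer $y$ with $|y-x|\le R$, and if $Mr_n\ge N$, then for $|z|\le N$
$$
u_n(x+z)-h(z)\le u_n(y)-h(y-x)\le u_n(x)+C'.
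$$
Thus $\tilde\tau_x(\omega,u_n)\in\Omega\times\Theta_N$. Together with Step 3 and the bound $a(Dw_n)\le1$, this gives
$$
\fint_{r_nQ}a(Dw_n)\le\mu_n(\Omega\times\Theta_N)+\fint_{r_nQ}{\bf 1}_{\Omega\setminus G_{j,m}}(\tau_x\omega)\,dx.
$$
Let $n\to\infty$, using \eqref{e.mean}, the portmanteau theorem and $\omega\in\Omega_0$, and then let $N\to\infty$. We obtain
$$
\fint_Qa(DW)\le\mu\big(\theta\le h+C'\text{ on }\R^d\big)+1-\P(G_{j,m}).
$$
If $\theta\le h+C'$ on $\R^d$, then $\br\cdot z\le h(z)$ for all $z$, which means that $\br\in K$. Letting $m\to\infty$ ends the proof.
\end{proof}

The theorem follows from two applications of this lemma.

\begin{proof}[Proof of Theorem \ref{t.main}]
By Lemma \ref{l.loc}, we may assume that $p$ is weakly extreme. Let $(K_k,a_k)$ satisfy \eqref{e.weak} for $Z=Z_c$, with $K_k$ shrinking to $p$.

The function $a_k$ vanishes at an interior point of $K_k$. Radial projection from this point identifies the cap $\partial K_k\cap\{a_k\ge0\}$ with a closed hemisphere (a point if $d=1$). So the cap is connected. Since it misses $Z_c$, it lies in one of the disjoint open sets $\{\Hm>c\}$ and $\{\Hp<c\}$, and after extraction it is the same one for all $k$. The change of unknown $u\mapsto-u$ replaces $(A,H)(q,x,\omega)$ by $(A,-H)(-q,x,\omega)$, preserves {\bf (H)}, and replaces $\Hb^\pm(q)$ by $-\Hb^\mp(-q)$. We may therefore assume that
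\begin{equation}\label{e.cap}
\Hm>c\quad\text{on }\partial K_k\cap\{a_k\ge0\}\ \text{ for all }k.
\end{equation}
By continuity $\Hm(p)\ge c$, and so $\Hm(p)=c$ because $p\in Z_c$. By compactness, \eqref{e.cap} persists if $K_k$ is replaced by a convex subset close enough to it in Hausdorff distance. Hence we may take $K_k$ strictly convex, and Lemma \ref{l.key} applies to each pair $(K_k,a_k)$.

First fix $k$, and choose $Q$ by Lemma \ref{l.Q}, with $e=Da_k$ and $\gamma=\kappa/2$. Lemma \ref{l.key} gives $\mu(\br\in K_k)\ge a_k(p)-\kappa/2>0$. By Lemma \ref{l.mu}, $K_k$ meets $E_c$. Since $k$ is arbitrary and $E_c$ is closed, $p\in E_c$. This is the first assertion.

We can now repeat the construction with $U(x)=p\cdot x$, by \eqref{e.U}, and with $Q=B_1$. The resulting measure $\mu$ does not depend on $k$. For each $k$ we have $W(x)=p\cdot x$, and Lemma \ref{l.key} gives $\mu(\br\in K_k)\ge a_k(p)\ge\kappa$. Therefore $\mu(\br=p)\ge\kappa$.

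The event $\{\br=p\}$ is invariant, and so is the conditioned measure $\mu'=\mu(\,\cdot\mid\br=p)$. Its first marginal is invariant and absolutely continuous with respect to $\P$, hence equal to $\P$ by ergodicity. For $\mu'$-a.e.\ $(\omega',\theta)$, the function $\chi=\theta-p\cdot x$ is a corrector at $p$ in the environment $\omega'$. By inner regularity, this holds on a $\sigma$-compact set of full $\mu'$-measure, whose projection on $\Omega$ has probability one.
\end{proof}

\section{The proof of Theorem \ref{t.hom}}

For the planar cases we need an elementary fact about curves.

\begin{lem}\label{l.graph}
Let $Z\subset\R^2$ coincide near $p$ with the graph of a continuous function $f$ which is not affine on any neighborhood of $p_1$. Then $p$ is a weakly extreme point of $Z$.
\end{lem}

\begin{proof}
Take $p=0$. For $s,t>0$, let $\ell_{s,t}$ be the affine function equal to $f$ at $-s$ and $t$. For small $r>0$, set
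$$
b=\max\big\{|\ell_{s,t}(0)|:\ 0<s,t\le r,\ \ 1/2\le s/t\le2\big\}.
$$
The maximum exists because $\ell_{s,t}(0)\to0$ as $s,t\to0$. With $m(t)=f(t)/t$, we have for these pairs $(s,t)$
$$
|m(t)-m(-s)|=|\ell_{s,t}(0)|\Big(\frac1s+\frac1t\Big)\le b\Big(\frac1s+\frac1t\Big).
$$
Given $0<|t|\le r$, follow the sequence $t,-2t,4t,\dots$ until its modulus lies in $(r/2,r]$, and then reach $r$ in at most two more steps of alternating sign, through $\pm r$. Summing the inequalities gives $|m(t)-m(r)|\le b\,(4/|t|+3/r)$. Hence $|f(t)-m(r)t|\le7b$ on $[-r,r]$, and in particular $b>0$.

Let $\ell=\ell_{s,t}$ attain the maximum. Then $|f-\ell|\le14b$ on $[-s,t]$ and, after changing the sign of $f$ if necessary, $\ell(0)=-b$. Put
$$
K=\{q:\ -s\le q_1\le t,\ \ |q_2-\ell(q_1)|\le15b\},\qquad a(q)=\frac{q_2-\ell(q_1)-b/2}{15b}.
$$
The graph meets $\partial K$ only above $-s$ and $t$, where $a<0$. Moreover, $a\le1$ on $K$, $a(0)=1/30$, and $K$ shrinks to $0$ as $r\to0$.
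\end{proof}

\begin{proof}[Proof of Theorem \ref{t.hom}]
By Corollary \ref{c.hull}, the closed set $E=\{\Hm=\Hp\}$ has convex hull $\R^d$. By Theorem \ref{t.main}, the locally extreme points of every $Z_c$ belong to $E$.
\smallskip

\emph{Case} (i). Isotropy and uniqueness in (H1) give $\Hb^\pm(q)=g^\pm(|q|)$. Suppose that $g^-(s)<g^+(s)$ for some $s\ge0$. As $E$ is unbounded, there is a first $s'>s$ at which $g^-=g^+$. Choose $c\in(g^-(s),g^+(s))$ different from $g^\pm(s')$, and let $t$ be the largest number in $[s,s']$ with $g^-(t)\le c\le g^+(t)$. Then $t<s'$ and $\partial B_t\subset Z_c\cap B_{s'}\subset\overline B_t$. The points with $|q|=t$ are thus locally extreme in $Z_c$, and so $g^-(t)=g^+(t)$. This contradicts the definition of $s'$. Hence $g^-=g^+=:g$.

Now let $p=|p|e$, with $|e|=1$, be as in the statement, and let $c=\Hb(p)$. If $g$ were constant on some interval $[|p|,|p|+\ep]$, then $\Hb$ would be constant on a segment centered at $p$ and orthogonal to $e$. So $g(|p|+t)\ne c$ for arbitrarily small $t>0$. For such $t$, the pair
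$$
K=\overline B_{|p|+t}\cap\{q:\ e\cdot(q-p)\ge-t\},\qquad a(q)=\frac13+\frac{2\,e\cdot(q-p)}{3t}
$$
satisfies \eqref{e.weak} with $\kappa=1/3$, and $K$ shrinks to $p$ as $t\to0$. Theorem \ref{t.main} provides the corrector.
\smallskip

\emph{Case} (iii). The set $E$ is unbounded above, and homogenization follows as in case (i), with $g^\pm=\Hb^\pm$ and $s\in\R$. If $\Hb$ is not constant near $p$, there are $e=\pm1$ and arbitrarily small $t>0$ with $\Hb(p+te)\ne\Hb(p)$. We then use $K=[p-t,p+t]$ and the same function $a$.
\smallskip

\emph{Case} (ii). For $\lambda\in(0,1]$, the function $\lambda v^{\delta,p}$ is a subsolution of \eqref{e.delta} for $\lambda p$, and the constant $-\delta^{-1}\inf_{x,\omega}H(p,x,\omega)$ is a supersolution for $p$. By \eqref{e.comp}, the functions $\Hb^\pm$ are coercive and
$$
0\le\Hb^\pm(\lambda p)\le\lambda\Hb^\pm(p).
$$
Fix $c>0$. On the ray of direction $e\in S^1$, each $\Hb^\pm$ takes the value $c$ exactly once, at a distance $\rho^\pm(e)>0$ which is continuous in $e$. We have
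$$
Z_c=\{te:\ e\in S^1,\ \rho^+(e)\le t\le\rho^-(e)\}.
$$
Suppose that the open set $\{\rho^+<\rho^-\}\subset S^1$ has a component $I$, and let $Y=\{te\in Z_c:\ t>0,\ e\in\overline I\}$. This compact set has nonempty interior. Thus $\conv Y$ has at least three extreme points, all of which belong to $Y$. Since $\rho^+=\rho^-$ on $\partial I$, at most two points of $Y$ have their direction in $\partial I$. So some extreme point has its direction $e$ in $I$. Near this point $Y$ and $Z_c$ coincide, so it is locally extreme in $Z_c$ and belongs to $E_c$. This means that $\rho^+(e)=\rho^-(e)$, a contradiction. Hence $\rho^+=\rho^-$ for every $c>0$, and $\Hm=\Hp$.

Let $p$ be as in the statement and $c=\Hb(p)>0$. Choose linear coordinates in which $p=(0,1)$. The involution $\Pi(q)=(q_1/q_2,1/q_2)$ of $\{q_2>0\}$ fixes $p$ and maps segments to segments. Near $p$ it maps the radial graph $Z_c$ to the graph of a continuous function, which is not affine on any neighborhood of $0$. If $a$ is affine, then so is $q\mapsto q_2\,a(\Pi(q))$, and $q_2$ is close to $1$ near $p$. Therefore $\Pi$ preserves weak extremality at $p$, and we conclude by Lemma \ref{l.graph} and Theorem \ref{t.main}.
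\smallskip

\emph{Case} (iv). Here $v^{\delta,q}=v^{\delta,(q_1,0)}-q_2/\delta$, so that $\Hb^\pm(q)=q_2+g^\pm(q_1)$. Since $\conv E=\R^2$, any component $I$ of $\{g^-<g^+\}$ is a bounded interval. The argument of case (ii), applied to $Y=Z_0\cap(\overline I\times\R)$, shows that there is no such component. The level sets of $\Hb$ are then continuous graphs, and we conclude again by Lemma \ref{l.graph} and Theorem \ref{t.main}.
\end{proof}

\section{The proofs of Theorem \ref{t.sharp} and Proposition \ref{p.three}}

As in the one-dimensional example of \cite{LS1}, the obstruction in Theorem \ref{t.sharp} is a potential which does not attain its infimum. We place it on a hierarchy of simplices.

\begin{proof}[Proof of Theorem \ref{t.sharp}]
\emph{Step 1: the medium.} Write $\sum_{i=0}^n\lambda_ie_i=0$ with $\lambda_i>0$. Any $n$ of the $e_i$ are linearly independent, so the linear map $Jx=(-\lambda_ie_i\cdot x)_{1\le i\le n}$ is onto $\R^n$. For $y\in\R^n$, put $y_0=y_1+\dots+y_n$, so that $(Jx)_0=\lambda_0e_0\cdot x$. Let $N=n+2$ and
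$$
\Delta=\Big\{y\in\R^n:\ y_i>\frac1N\ \text{ for }1\le i\le n,\quad y_0<\frac{n+1}N\Big\}.
$$
On $\overline\Delta$ we have $0<y_i<1$ for all $0\le i\le n$. We regard $\Delta$ as a subset of $\T^n=\R^n/\Z^n$, and let $\psi=\dist(\cdot,\T^n\setminus\Delta)\le1$.

Let $\Omega$ be the compact group of sequences $(\omega_k)_{k\ge0}$ in $\T^n$ with $N\omega_{k+1}=\omega_k$, and let $\P$ be its Haar measure. Set $(\tau_x\omega)_k=\omega_k+N^{-k}Jx$. This action is by translations along a dense subgroup, and is therefore ergodic. Define
$$
V(x,\omega)=\sum_{k\ge0}2^{-k}\psi\big((\tau_x\omega)_k\big),
$$
$$
H(q,x,\omega)=\dist(q,T)+V(x,\omega)\min\big\{1,|q-e_0|,\dots,|q-e_n|\big\}.
$$
This Hamiltonian is uniformly Lipschitz and coercive, so {\bf (H)} holds with $A=0$. Truncating the series gives Hamiltonians which are periodic in suitable linear coordinates and converge uniformly to $H$. They homogenize by \cite{LPV}, and so does $H$ by comparison. Clearly $\Hb\ge\dist(\cdot,T)$.
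\smallskip

\emph{Step 2: $\Hb(0)=0$.} Fix $\omega$, and call the components of $\{x:(\tau_x\omega)_k\in\Delta\}$ the cells of generation $k$. Each cell has the form $\{x:\ e_i\cdot x<b_i\text{ for }0\le i\le n\}$, and cells of the same generation have disjoint closures. If $x$ is on the boundary of a cell of generation $k$, then one of the coordinates $y_0,\dots,y_n$ of $(\tau_x\omega)_k$ lies in $N^{-1}\Z$. The same coordinate of $(\tau_x\omega)_j$ then vanishes modulo $1$ for all $j<k$, so $x$ is not in the closure of any cell of lower generation. Consequently, among the cells of generation at most $k$, those which are maximal for inclusion form a locally finite family with disjoint closures.

Let $\phi_k=\max_i(e_i\cdot x-b_i)$ on each of these maximal cells and $\phi_k=0$ elsewhere. This function is bounded, Lipschitz and nonpositive. Near the closure of a maximal cell,
$$\phi_k=\max_i\,\min\{0,e_i\cdot x-b_i\}.$$
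A test function touching $\phi_k$ from above there also touches one of the functions $\min\{0,e_i\cdot x-b_i\}$. Its gradient thus lies in $[0,e_i]$, and equals $e_i$ if the contact point is inside the cell. Outside the maximal cells we have $V\le2^{-k}$. It follows that $H(D\phi_k,x,\omega)\le2^{-k}$ in $\R^d$. Comparison gives $v^{\delta,0}\ge\phi_k-2^{-k}/\delta$, so that $\Hb(0)\le2^{-k}$ for every $k$.
\smallskip

\emph{Step 3: absence of correctors.} Fix a closed ball $B\subset\Delta$ and an integer $j$ such that every coset of $N^{-j}\Z^n$ meets $B$. Given $\omega_0,\dots,\omega_k$, the probability that $\omega_{k+j}\in B$ is at least $N^{-jn}$. Hence, almost surely, $\omega_k\in B$ for infinitely many $k$. For such $\omega$ we have $V(x,\omega)>0$ for all $x$, so that $H(\cdot,x,\omega)$ vanishes only at the $e_i$.

Take such an $\omega$ in $\Omega_0$, and let $\chi$ be a corrector at a point $q$ of $Y:=\{\Hb=0\}$. Its constant is $0$ by Lemma \ref{l.ident}. For each $\eta>0$, the function $\chi-\eta\sqrt{1+|x|^2}$ attains its maximum at some $x$, and there $H(q',x,\omega)\le0$ for some $q'$ with $|q'-q|\le\eta$. Therefore $q\in\{e_0,\dots,e_n\}$.

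We know that $0\in Y\subset T$. Suppose that $te_i\notin Y$ for some $t\in(0,1]$, and let $t'$ be the largest number in $[0,t]$ with $t'e_i\in Y$. Then $t'e_i$ is locally extreme in $Y$. This is clear if $t'>0$, and for $t'=0$ it follows from the linear independence of the $e_l$, $l\ne i$. Theorem \ref{t.main} gives a corrector at $t'e_i$, which we have just excluded. Thus $Y=T$.
\smallskip

\emph{Step 4: the equivalence.} Local extremality passes to closed subsets containing $p$, so (a) implies (b) by Theorem \ref{t.main}. If (a) fails, then $p$ is a convex combination of points of $Z\setminus\{p\}$ which are as close to $p$ as we wish. A minimal such family $p+e_0,\dots,p+e_n$ spans a simplex with $p$ in its relative interior, and $p+T\subset Z$. The Hamiltonian $H(q-p,x,\omega)$ shows that (b) fails.
\end{proof}

The last proof turns a known planar counterexample into a homogeneous one by adding a variable.

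\begin{proof}[Proof of Proposition \ref{p.three}]
By \cite{Z} (see also \cite{FS}), there is a stationary ergodic first-order Hamiltonian $G_0(p',x',\omega)$ on $\R^2$ which does not homogenize and which is Lipschitz, coercive and bounded for bounded $p'$, uniformly in $(x',\omega)$. We realize it on the space of coefficients, with locally uniform convergence. The functions $\overline G_0^\pm$ defined by \eqref{e.Hpm} then differ on some ball. In view of the Lipschitz bound, we can modify $G_0$ for large $|p'|$, without changing them on this ball, so that $G_0=|p'|$ outside a compact set.

Write $p=(p',p'')\in\R^2\times\R^{d-2}$, and similarly for $x$. Let $G(p,x,\omega)=G_0(p',x',\omega)+|p''|$. Then $\overline G^\pm(p)=\overline G_0^\pm(p')+|p''|$, so that, for large $M$, the set $\{\overline G^-\le M\le\overline G^+\}$ has nonempty interior. Along rays we have $t\frac d{dt}G(tp,x,\omega)=G(tp,x,\omega)+O(1)$. For large $M$, the relation
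$$G\big(p/H(p,x,\omega),x,\omega\big)=M\qquad(p\neq0,\ H>0)$$
therefore defines a positively $1$-homogeneous Hamiltonian $H$ which is uniformly Lipschitz and coercive. Moreover, for each $\eta>0$ there is $\eta'>0$ such that $\pm(H-1)\ge\eta$ implies $\pm(G-M)\ge\eta'$. Both $G$ and $H$ satisfy {\bf (H)} with $A=0$.

Suppose that $\Hm(q)>1$. By Lemma \ref{l.env}, there is $\eta'>0$ such that, almost surely, for every $R$ and all small $\delta$,
$$G(q+Dv^{\delta,q},x,\omega)\ge M+\eta'\quad\text{in }B_{R/\delta}.$$
Fix $\lambda\in(0,1)$, and let $w$ solve \eqref{e.delta} for $G$ and $q$, with discount $\lambda\delta$. Let $\Lambda$ be given by (H2) for $G$ with tolerance $\eta'/2$, and let $z$ maximize $w-v^{\delta,q}-|x|/\Lambda$. Then $|z|\le C\Lambda/(\lambda\delta)$ and $w(0)\le w(z)+C/\delta$, with $C$ independent of $\lambda$ and $\delta$. For small $\delta$, (H2) gives $-\lambda\delta w(z)\ge M+\eta'/2-C\Lambda\delta$. Hence $\overline G^-(q)\ge M+\eta'/2-C\lambda$, which exceeds $M$ when $\lambda$ is small. In the same way, $\Hp(q)<1$ implies $\overline G^+(q)<M$.

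The level set $Z_1$ of $H$ thus contains $\{\overline G^-\le M\le\overline G^+\}$, and has nonempty interior. If homogenization held, $\Hb$ would be positively $1$-homogeneous and $Z_1=\{\Hb=1\}$ would have empty interior.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} S. Armstrong and P. Cardaliaguet. Stochastic homogenization of quasilinear Hamilton-Jacobi equations and geometric motions. \emph{J. Eur. Math. Soc.} 20 (2018), 797--864.

\bibitem{ATY1} S. Armstrong, H. V. Tran and Y. Yu. Stochastic homogenization of a nonconvex Hamilton-Jacobi equation. \emph{Calc. Var. Partial Differential Equations} 54 (2015), 1507--1524.

\bibitem{ATY2} S. Armstrong, H. V. Tran and Y. Yu. Stochastic homogenization of nonconvex Hamilton-Jacobi equations in one space dimension. \emph{J. Differential Equations} 261 (2016), 2702--2737.

\bibitem{CS} P. Cardaliaguet and P. E. Souganidis. On the existence of correctors for the stochastic homogenization of viscous Hamilton-Jacobi equations. \emph{C. R. Math. Acad. Sci. Paris} 355 (2017), 786--794; arXiv:1704.07602.

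\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions. User's guide to viscosity solutions of second order partial differential equations. \emph{Bull. Amer. Math. Soc.} 27 (1992), 1--67.

\bibitem{DH} M. Damron and J. Hanson. Busemann functions and infinite geodesics in two-dimensional first-passage percolation. \emph{Comm. Math. Phys.} 325 (2014), 917--963.

\bibitem{D} A. Davini. Stochastic homogenization of nondegenerate viscous HJ equations in 1d. arXiv:2306.12145.

\bibitem{Fe} B. Fehrman. A partial homogenization result for nonconvex viscous Hamilton-Jacobi equations. arXiv:1402.5191.

\bibitem{Fel} W. M. Feldman. Mean curvature flow with positive random forcing in 2-d. arXiv:1911.00488.

\bibitem{FFZ} W. M. Feldman, J.-B. Fermanian and B. Ziliotto. An example of failure of stochastic homogenization for viscous Hamilton-Jacobi equations without convexity. arXiv:1905.07295.

\bibitem{FS} W. M. Feldman and P. E. Souganidis. Homogenization and non-homogenization of certain non-convex Hamilton-Jacobi equations. \emph{J. Math. Pures Appl.} 108 (2017), 751--782.

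\bibitem{FI} J. Fischer and J. Ingmanns. Quantitative homogenization of forced geometric motions through random fields of obstacles. arXiv:2603.12179.

\bibitem{G1} H. Gao. Random homogenization of coercive Hamilton-Jacobi equations in 1d. arXiv:1507.07048.

\bibitem{G2} H. Gao. Stochastic homogenization of certain nonconvex Hamilton-Jacobi equations. arXiv:1803.08633.

\bibitem{JKO} V. V. Jikov, S. M. Kozlov and O. A. Oleinik. \emph{Homogenization of Differential Operators and Integral Functionals}. Springer, 1994.

\bibitem{J} G. Jin. Adding viscosity can destroy stochastic homogenization of quasiconvex Hamilton-Jacobi equations. arXiv:2612.01450.

\bibitem{KRV} E. Kosygina, F. Rezakhanlou and S. R. S. Varadhan. Stochastic homogenization of Hamilton-Jacobi-Bellman equations. \emph{Comm. Pure Appl. Math.} 59 (2006), 1489--1521.

\bibitem{KY} E. Kosygina and A. Yilmaz. Homogenization of nonconvex viscous Hamilton-Jacobi equations in stationary ergodic media in one dimension. \emph{Nonlinearity} 38 (2025), 075017.

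\bibitem{LPV} P.-L. Lions, G. Papanicolaou and S. R. S. Varadhan. Homogenization of Hamilton-Jacobi equations. Unpublished manuscript, 1987.

\bibitem{LS1} P.-L. Lions and P. E. Souganidis. Correctors for the homogenization of Hamilton-Jacobi equations in the stationary ergodic setting. \emph{Comm. Pure Appl. Math.} 56 (2003), 1501--1524.

\bibitem{LS2} P.-L. Lions and P. E. Souganidis. Homogenization of ``viscous'' Hamilton-Jacobi equations in stationary ergodic media. \emph{Comm. Partial Differential Equations} 30 (2005), 335--375.

\bibitem{LS3} P.-L. Lions and P. E. Souganidis. Homogenization of degenerate second-order PDE in periodic and almost periodic environments and applications. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 22 (2005), 667--677.

\bibitem{QTY} J. Qian, H. V. Tran and Y. Yu. Min-max formulas and other properties of certain classes of nonconvex effective Hamiltonians. arXiv:1701.01065.

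\bibitem{RT} F. Rezakhanlou and J. E. Tarver. Homogenization for stochastic Hamilton-Jacobi equations. \emph{Arch. Ration. Mech. Anal.} 151 (2000), 277--309.

\bibitem{S} P. E. Souganidis. Stochastic homogenization of Hamilton-Jacobi equations and some applications. \emph{Asymptot. Anal.} 20 (1999), 1--11.

\bibitem{Z} B. Ziliotto. Stochastic homogenization of nonconvex Hamilton-Jacobi equations: a counterexample. \emph{Comm. Pure Appl. Math.} 70 (2017), 1798--1809.

\end{thebibliography}

\end{document}
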